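\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}
\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propo}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newcommand{\rem}{\smallskip\noindent\textit{Remark:} }
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\W}{\mathbb W}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\I}{\mathcal I}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\J}{\mathbf J}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\sss}{\mathrm{ss}}
\DeclareMathOperator{\Bun}{Bun}
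\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\JL}{JL}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Ig}{Ig}

\begin{document}

\title[Local-global compatibility for discrete parameters]
{Fargues's local-global compatibility for discrete parameters and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fargues conjectured that the Hecke eigensheaf of a discrete $L$-parameter can be cut out
of the direct image of the Hodge--Tate period map of a Shimura variety. We prove this for
compact unitary Shimura varieties of any signature at an odd split prime, for parameters
with arbitrary monodromy. In general we cut out the sheaf with the Hecke operators away
from $p$ and the excursion operators at $p$; for the simple Shimura varieties studied by
Shin the Hecke operators suffice. As an application we compute the corresponding part of
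the cohomology of Igusa varieties in each degree.

\medskip
\noindent\textsc{R\'esum\'e.}
Nous d\'emontrons la compatibilit\'e local-global conjectur\'ee par Fargues pour les
vari\'et\'es de Shimura unitaires compactes de signature quelconque, en un premier impair
d\'ecompos\'e, et pour tout param\`etre discret. Le faisceau est d\'ecoup\'e par les
op\'erateurs de Hecke et d'excursion; pour les vari\'et\'es simples \'etudi\'ees par Shin,
les premiers suffisent. Nous en d\'eduisons, degr\'e par degr\'e, la partie correspondante
de la cohomologie des vari\'et\'es d'Igusa.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In his geometrization of the local Langlands correspondence, Fargues conjecturally attached
to a discrete parameter $\phi$ of a $p$-adic group $G$ a Hecke eigensheaf $\F_\phi$ on the
stack $\Bun_G$. He also predicted, cf.\ \cite[\S 7]{Fa}, that this local object appears in
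Shimura varieties: the part of the sheaf $R\pi_{HT,*}\overline\Q_\ell$ of Caraiani--Scholze
\cite{CS} belonging to an automorphic representation with parameter $\phi$ at $p$ should be
a multiple of the pullback of $\F_\phi$. By \cite{Zh,DHKZ1,DHKZ2}, the sheaf
$R\pi_{HT,*}\overline\Q_\ell$ descends to the \emph{Igusa sheaf} $\I$ on an open substack
$U_\mu$ of $\Bun_G$, so the question can be asked directly on $U_\mu$. See \cite{CHZ} for a
recent discussion and for conjectural generalizations.

For $GL_n$ and $\phi$ irreducible, everything is supported on the basic stratum, and the
prediction comes down to $p$-adic uniformization and the theorem of Ansch\"utz--Le Bras
\cite{AL}. The parameters treated in \cite{Ha,HL,Ng} are semisimple and sufficiently
general, and there the sheaves split as direct sums over the strata. When $\phi$ has
monodromy, the strata are glued together and the gluing is part of the conjecture. In that
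case the Euler characteristics of the stalks of $\I$ are given by trace formulas
\cite{HT,Sh1}, and in signature $(1,n-1)$ Boyer \cite{Bo2} computed the individual
cohomology groups. To our knowledge the sheaf itself had not been identified. The
categorical local Langlands correspondence, cf.\ \cite{HM}, and the spectral constructions
of eigensheaves, cf.\ \cite{BK,Ca}, concern the local side of the question.

Let $\Sh$ be a compact unitary Shimura variety of any signature over a CM field $F$, and let
$p$ be an odd split prime, as in \S\ref{s-igusa}. Let $\Pi$ be an automorphic representation
occurring in its cohomology, and $\m$ its maximal ideal in the spherical Hecke algebra away
from $p$. We write $\I[\Pi]$ for the summand of $\I_\m$ on which the excursion operators
have the same generalized eigenvalues as on $\Pi_p$.

\begin{thm*}[cf.\ theorems \ref{thm-global}, \ref{thm-igusa} and \ref{thm-simple}]
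Suppose that the parameter $\phi$ of $\Pi_p$ is discrete. Let $\F_\phi$ be the Hecke
eigensheaf with eigenvalue $\phi$ and stalk $\Pi_p$ at the trivial bundle; it exists and is
unique as a sheaf.
\begin{enumerate}
\item There is a non-zero finite-dimensional vector space $\mathsf M(\Pi)$ such that
\[ \I[\Pi]\simeq \mathsf M(\Pi)\otimes \F_\phi|_{U_\mu}. \]
\item If $p$ is unramified in $F$, the $[\Pi]$-part of the cohomology of each Igusa variety
lies in the middle degree. Up to a character, it is $\mathsf M(\Pi)$ tensored with the
Jacquet--Langlands transfer of a Jacquet module of $\Pi_p$.
\item For the simple Shimura varieties of \cite{Sh1}, whose signature is arbitrary, we have
$\I[\Pi]=\I_\m$.
\end{enumerate}
\end{thm*}

\rem Parts (1) and (3) together are the conjecture in its original form, which uses only
Hecke operators. Part (3) relies on the trace formula for Igusa varieties, and we do not
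prove the equality $\I[\Pi]=\I_\m$ where that formula is unavailable.

\smallskip
The theorem follows from a local rigidity statement, theorem \ref{thm-local}. Roughly, if a
sheaf on $U_\mu$ has the semisimple parameter of a generalized Steinberg representation
$\pi$, and if its Hecke transform has no degenerate constituent at the trivial bundle, then
that single stalk determines the sheaf.

The strategy is as follows. Near $\phi^{\sss}$ the Hecke operators break up into commuting
equivalences $T_\lambda$ indexed by a lattice, as they do in \cite{AL,Ng}, and the monodromy
gives maps between them. Cutting the space of modifications into affine cells shows that the
$T_\lambda$ commute with constant terms. The stability of the bundles $\OO^n$ and $\OO(1/n)$
then allows only one irreducible representation in the stalk of $T_\lambda i_{1!}\pi$ at the
trivial bundle, and on a cone of weights $\lambda$ it is the non-degenerate one. This has two
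consequences. With the theorems of Boyer and Dat on the Lubin--Tate tower, it makes the
monodromy maps invertible on these stalks. It also lets us detect each stratum of $U_\mu$
from the trivial bundle, by rounding its slopes to a weight.

The last section contains the global results. We also find there that the $\Pi$-part of the
cohomology of $\Sh$ is Frobenius semisimple at $p$, with the expected monodromy.

\section{Review on representations of linear groups}

Fix $\ell\neq p$, put $\Lambda=\overline\Q_\ell$ and choose $\Lambda\simeq\mathbb C$.
Representations are smooth over $\Lambda$ and Jacquet functors are normalized. A
\emph{constituent} of a complex is an irreducible subquotient of its cohomology.

\subsection{Elliptic representations}

Until \S\ref{s-global} we consider a pair $(G,\pi)$, where
$G=\prod_v\Res_{K_v/\Q_p}GL_{n_v}$ is a finite product and $\pi=\boxtimes_v\pi_v$ is
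irreducible and essentially square-integrable. We drop the index $v$ when working in one
factor. There $n=tg$, and the cuspidal support of $\pi$ is a segment of representations of
$GL_g(K)$. We number it so that the minimal Jacquet module of $\pi$ is
$\rho_1\otimes\dots\otimes\rho_t$. The parameter $\phi$ of $\pi$ has semisimplification
$\sigma_1\oplus\dots\oplus\sigma_t$, with the $\sigma_i$ irreducible and pairwise
non-isomorphic. Its monodromy maps each of them isomorphically to a neighbour, except for the
one at the end of the chain.

\begin{nota}\label{nota-weights}
Put $\Sigma_v=\{1,\dots,t_v\}$ and $\Sigma=\coprod_v\Sigma_v$. Let $(e_i)$ be the basis of
$\Z^\Sigma$, and $\alpha_i=e_i-e_{i+1}$ for $i,i+1$ in the same factor. For $J\subset\Sigma$
put $\lambda_J=\sum_{i\in J}\lambda_i$. The \emph{degree} of $\lambda$ is
$(\lambda_{\Sigma_v})_v$. A weight of degree zero equals $\sum_i\lambda_{[1,i]}\alpha_i$, and
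we write $\lambda\geq0$ if all these coefficients are non-negative. The \emph{balanced
weight} $\lambda(d)$ of degree $d$ is defined in each factor by
\[ \lambda(d)_{[1,i]}=\lfloor id/t\rfloor\qquad(1\leq i\leq t). \]
Its coordinates are $\lfloor d/t\rfloor$ or $\lceil d/t\rceil$.
\end{nota}

\begin{defin}
A \emph{cutting} $\J$ is the choice, in each factor, of a partition $(J_1,\dots,J_k)$ of
$\{1,\dots,t\}$ into intervals, listed in any order. It is \emph{increasing} if
$J_1<\dots<J_k$ in each factor.
\end{defin}

A cutting defines a standard parabolic subgroup $P_\J$, with Levi $M_\J$ having blocks of
size $g|J_a|$. Let $\pi_\J$ be the essentially square-integrable representation of $M_\J$
whose $a$-th block has cuspidal support $(\rho_i)_{i\in J_a}$. Then $(M_\J,\pi_\J)$ is again a
pair as above, with the same set $\Sigma$. We write $r_\J$ for the summand of the Jacquet
functor $r_{P_\J}$ with the cuspidal support of $\pi_\J$.

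\begin{propo}[cf.\ {\cite[\S 2]{Ze}}]\label{prop-zel}
The irreducible representations $\pi'$ with the cuspidal support of $\pi$ correspond to the
orientations of the edges $\{i,i+1\}$ of $\Sigma$. We have $r_\J(\pi')\neq0$ if and only if no
arrow goes from a later block of $\J$ to an earlier one. Moreover $r_\J(\pi)=\pi_\J$ if $\J$
is increasing, and $r_\J(\pi)=0$ otherwise.
\end{propo}

\begin{defin}
A complex is \emph{$\pi$-primary} if its total cohomology has finite length and all its
constituents are isomorphic to $\pi$.
\end{defin}

\rem If $E\neq0$ is $\pi$-primary, then $\RHom_G(\pi,E)\neq0$, because $\pi$ embeds in the
lowest cohomology group of $E$.

\subsection{Inner forms}

For an inner form $G'$ of $G$, the semisimple parameter of an irreducible representation is
defined by the Jacquet--Langlands transfer of its cuspidal support. It agrees with the
Fargues--Scholze parameter, cf.\ \cite[Theorem 1.0.3]{HKW}.

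\begin{lemma}\label{lem-inner}
Let $\tau$ be an irreducible representation of $G'$ with semisimple parameter $\phi^{\sss}$.
\begin{enumerate}
\item A supercuspidal constituent of a Jacquet module of $\tau$ has the semisimple parameter
of $\pi_\J$ for some cutting $\J$.
\item If all the cuttings so obtained from standard parabolic subgroups are increasing, then
$\tau\simeq\JL(\pi)$.
\item If $\tau$ is supercuspidal, it is the only irreducible representation of $G'$ with this
semisimple parameter.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{DKV}, a supercuspidal representation of $GL_m(D)$ transfers to a generalized
Steinberg representation, and the length of its segment depends only on $D$ and $g$. This
gives (1) and (3). In (2), the cuspidal exponents of $\tau$ are exponents of $\pi$, so $\tau$
is essentially square-integrable by Casselman's criterion.
\end{proof}

\section{Review on the geometric objects}

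\subsection{Sheaves on $\Bun_G$}

We use the following results of \cite[Chapters VII, IX, X]{FS}. The stack $\Bun_G$ over
$\overline{\mathbb F}_p$ is the product of the stacks of rank $n_v$ bundles on the
Fargues--Fontaine curves of the $K_v$. Put $\D=D_{\mathrm{lis}}(\Bun_G,\Lambda)$.
\begin{itemize}
\item Each bundle $b$ defines a stratum $i_b$, whose category of sheaves is the derived
category of representations of $G_b$. The stalk functors $i_b^*$ are jointly conservative.
The semistable, or basic, strata are open, and $b=1$ denotes the trivial bundle.
\item Each representation $V$ of $\widehat G$ defines a Hecke operator $T_V$, adjoint on both
sides to $T_{V^\vee}$. It preserves compact objects, and also ULA objects, which are those
with admissible stalks. An object with both properties has stalks of finite length.
\item Quasi-coherent sheaves on the stack $X$ of $L$-parameters act on $\D$. The vector bundle
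attached to $V$ acts by $T_V$, compatibly with the Weil group actions, and functions act by
the excursion operators.
\end{itemize}
For a given factor, $T$ denotes the operator of the standard representation. It is defined by
the modifications $\E\subset\E'$ of length one, with the shift and twist
$\langle n-1\rangle$, where $\langle k\rangle=[k](k/2)$. We normalize it to raise the degree
by one, and we normalize parameters to be the eigenvalues of $T$. Other conventions replace
all parameters by their duals.

\begin{nota}
Let $\mu$ be a dominant cocharacter of $G$ and $V_\mu$ the irreducible representation of
highest weight $\mu$. In each factor, let $\bar\mu\in\Z^n$ be the sum of the components of
$\mu$ over the embeddings of $K$. Let $U_\mu\subset\Bun_G$ be the open substack of bundles
whose vector of slopes is dominated by $\bar\mu$ in each factor. Put
\[ \Gamma_\mu(A)=i_1^*T_{V_\mu^\vee}A. \]
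\end{nota}

The sheaves $T_{V_\mu}i_{1!}E$ are supported on $U_\mu$. By adjunction, $\Gamma_\mu(A)$
depends only on $A|_{U_\mu}$.

\subsection{Hecke operators near a discrete parameter}\label{s-local-model}

Let $\n$ be the maximal ideal of $\phi^{\sss}$ in the ring of functions on its connected
component of $X$. Let $\D_\pi\subset\D$ be the category of objects which live over this
component and are $\n$-power torsion. The constituents of their stalks have parameter
$\phi^{\sss}$. The projection $R\Gamma_\n:\D\to\D_\pi$ commutes with colimits, stalks and
Hecke operators. The object
\[ S=i_{1!}\pi \]
lies in $\D_\pi$, and it is compact and ULA.

The spectral action on $\D_\pi$ extends to the base change $\widehat X$ of $X$ to the
completed local ring at $\n$. Since the $\sigma_i$ are distinct, the Weil part of the
universal Weil--Deligne representation on $\widehat X$ is
$\bigoplus_i\sigma_i\otimes\mathrm{unr}(1+u_i)\otimes\LL_i$, for line bundles $\LL_i$. The
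monodromy operator is given by maps $y_i$ between the $\LL_i$ of consecutive indices, all in
the same direction. Thus
\[ \widehat X=\bigl[\Spec\bigl(\Lambda[[u_i]][y_i]/(y_i(u_i-u_{i+1}))\bigr)\big/\Gm^\Sigma\bigr]. \]
The parameter $\phi$ is the point $u_i=0$, $y_i=1$.

\rem The direction is $y_i:\LL_{i+1}\to\LL_i$. To be independent of normalizations we check
this in the proof of proposition \ref{prop-LT}, and we do not use it before.

\begin{nota}
For $\lambda\in\Z^\Sigma$, let $T_\lambda$ be the self-equivalence of $\D_\pi$ given by
$\LL^\lambda=\bigotimes\LL_i^{\lambda_i}$, and put $T_i=T_{e_i}$. For $\lambda\geq0$, the
corresponding monomial in the $y_i$ is a natural transformation
$y^\lambda:\mathrm{Id}\to T_\lambda$. Finally put
\[ h_\lambda(A)=i_1^*T_\lambda A. \]
\end{nota}

\begin{lemma}\label{lem-split}
Let $A\in\D_\pi$.
\begin{enumerate}
\item We have $T_VA\simeq\bigoplus_\lambda V_{(\lambda)}\otimes T_\lambda A$, where the
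$V_{(\lambda)}$ are the weight spaces of $V$ for the centralizer $\Gm^\Sigma$ of $\phi^{\sss}$.
\item Let $f\in\Lambda[W_K]$ act on $\sigma_i$ by an idempotent of rank one, and by zero on
the other $\sigma_j$. Then $(TA)[f^{-1}]\simeq T_iA$.
\item If $f$ acts by zero on $\phi^{\sss}$, then $(TA)[f^{-1}]=0$. This holds for an arbitrary
semisimple parameter.
\end{enumerate}
\end{lemma}

\begin{proof}
The stack $\widehat X$ has a single closed point $B\Gm^\Sigma$. An isomorphism between the
fibres of two vector bundles at this point lifts to a map, by linear reductivity, and the lift
is invertible. This proves (1).

In (2) the characteristic polynomial of $f$ on the tautological bundle is $(Y-1)Y^{n-1}$
modulo $\n$. By Hensel's lemma this bundle is the sum of a line bundle on which $f$ is
invertible and a bundle on which $f$ is nilpotent modulo $\n$. The line bundle is $\LL_i$, by
its closed fibre. On torsion objects, inverting $f$ kills the contribution of the second
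summand. The same argument gives (3).
\end{proof}

In particular $T_\lambda$ shifts the connected components of $\Bun_G$ by the degree of
$\lambda$, and the stalks of $T_\lambda S$ have finite length.

\section{A filtration of the constant term}

In this section we need $!$-direct images with coefficients in $\Lambda$. We take the
six-functor formalism obtained from motivic sheaves by extending scalars along the
$\ell$-adic realization. On $\Bun_G$ it gives back $\D$ and its Hecke operators, cf.\
\cite{Sc}. The constant term functors are those of \cite{HHS}.

\subsection{Constant terms and modifications}

Let $P$ be a standard parabolic subgroup with Levi $M$, and consider
\[ \Bun_G\xleftarrow{\ \mathsf p\ }\Bun_P\xrightarrow{\ \mathsf q\ }\Bun_M. \]
In a factor with block sizes $n_1,\dots,n_k$, a point of $\Bun_P$ is a flag of subbundles
$\E_{\leq1}\subset\dots\subset\E_{\leq k}=\E$ with graded pieces of rank $n_a$. Write
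$T^{(a)}$ for the standard Hecke operator of the $a$-th block. Put $n_{<a}=\sum_{a'<a}n_{a'}$,
define $n_{>a}$ likewise, and put $w_a=n_{>a}-n_{<a}$.

The next lemma is the analogue for constant terms of the usual filtration on the Hecke
transform of an Eisenstein series, cf.\ \cite{BG,Ha}.

\begin{lemma}\label{lem-filtration}
The object $\mathsf q_!\mathsf p^*TA$ has a finite $W_K$-equivariant filtration with graded
pieces $T^{(a)}\mathsf q_!\mathsf p^*A\langle w_a\rangle$, for $1\leq a\leq k$.
\end{lemma}

\begin{proof}
By base change, this object is the $!$-direct image of the pullback of $A\langle n-1\rangle$
to the stack of modifications $\E\subset\E'$ at a point $x$, with a flag on $\E'$. Stratify
this stack by the least $a$ such that $\E'_{\leq a}\not\subset\E$. On the $a$-th stratum the
flag induces a flag on $\E$ with the same graded pieces, except for the $a$-th, which undergoes
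a modification of length one.

Conversely, take a flagged bundle $\E$ and an upper modification of its $a$-th graded piece.
The latter is a line in the fibre at $x$ of $(\E_{\leq a}/\E_{\leq a-1})(x)$. To give $\E'$ is
to lift this line to the fibre of $\E_{\leq a}(x)$, and the lifts form an affine space of
dimension $n_{<a}$. This contributes $\langle-2n_{<a}\rangle$, and
$(n-1)-2n_{<a}=(n_a-1)+w_a$. The construction takes place over the moduli space
$\mathrm{Div}^1$ of the point $x$, so it is $W_K$-equivariant.
\end{proof}

\begin{defin}
Let $\CT_P$ be $\mathsf q_!\mathsf p^*$ with the following normalization. We shift by
$[-\sum_aw_ad_a]$ on the component of degrees $(d_a)$. We also tensor with the rank one local
system, attached to a product of powers of the $|\det_a|$, which removes the Tate twists
$(w_a/2)$.
\end{defin}

Then $\CT_P(TA)$ has a $W_K$-equivariant filtration with graded pieces $T^{(a)}\CT_P(A)$.

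\subsection{Stalks of the constant term}

We call an $M$-bundle $c$ \emph{dominant} if its blocks are semistable and, in each factor,
their slopes are non-increasing. Let $b$ be the associated $G$-bundle. Then $M_c$ is the Levi
of a standard parabolic subgroup $P_c$ of $G_b$. We put
$\delta_b=\langle2\rho,\nu_b\rangle$, which is the sum over the factors of $\sum_aw_ad_a$.

\begin{lemma}\label{lem-stalk}
Let $c$ be dominant.
\begin{enumerate}
\item There is a character $\eta_c$ of $M_c$ such that, for all $A\in\D$,
\[ i_c^*\CT_P(A)\simeq r_{P_c}(i_b^*A)\otimes\eta_c\,[\delta_b]. \]
\item Let $\tau$ be an irreducible representation of $G_b$. If $(\phi_a)$ is the semisimple
parameter of a constituent of $i_c^*\CT_P(i_{b!}\tau)$, then $\bigoplus_a\phi_a$ is the
parameter of $i_{b!}\tau$.
\item If $c'$ is a dominant refinement of $c$ for $P'\subset P$, then $i_{c'}^*\CT_{P'}(A)$ is
the Jacquet module of $i_c^*\CT_P(A)$. In particular $i_1^*\CT_P(A)\simeq r_P(i_1^*A)$.
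\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the condition on slopes, every flag with graded bundle $c$ splits locally. So the
preimage of the stratum $c$ is the classifying stack of an extension of $P_c$ by a connected
group, which is an iterated extension of positive Banach--Colmez spaces of total dimension
$\delta_b$, cf.\ \cite[III.5]{FS}. Up to characters, the connected group contributes the shift
$[2\delta_b]$ to $\mathsf q_!$, and the unipotent radical of $P_c$ contributes its
coinvariants.

(2) By (1) and \cite[IX.7.2, IX.7.3]{FS}, the parameter of $i_{b!}\tau$ is
$\bigoplus\phi_a\otimes\epsilon_a$, for characters $\epsilon_a$ which depend only on $c$. To
compute them, choose $\tau$ so that the constituent is a character of $M_c$ in general
position. Then each $\phi_a$ is a segment of characters.

Suppose that a character $\chi$ in $\phi_a$ does not occur in
$\bigoplus\phi_{a'}\otimes\epsilon_{a'}$. Take $f\in\Lambda[W_K]$ equal to $1$ on $\chi$ and to
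$0$ on all the other characters involved. Localize the filtration of $\CT_P(Ti_{b!}\tau)$ at
$(\phi_{a'})_{a'}$ and invert $f$. By lemma \ref{lem-split} the total object vanishes while
exactly one graded piece survives, which is absurd. By general position it follows that
$\phi_a\simeq\phi_a\otimes\epsilon_a$. For a segment of characters this forces
$\epsilon_a=1$.

(3) By (1) the two functors differ by a character, and by (2) this character is trivial.
\end{proof}

\begin{nota}
For a cutting $\J$, let $\CT_\J:\D_\pi\to\D_{\pi_\J}$ be $\CT_{P_\J}$ followed by the
projection to $\D_{\pi_\J}$.
\end{nota}

\begin{propo}\label{prop-commute}
Let $A\in\D_\pi$ and $\lambda\in\Z^\Sigma$.
\begin{enumerate}
\item We have $\CT_\J(T_\lambda A)\simeq T_\lambda\CT_\J(A)$, and hence
$r_\J(h_\lambda(A))\simeq h_\lambda(\CT_\J A)$.
\item If $r_\J(h_\lambda(A))\neq0$, then some bundle $b$ with $i_b^*A\neq0$ has a flag whose
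$a$-th graded piece has rank $g|J_a|$ and degree $-\lambda_{J_a}$.
\end{enumerate}
\end{propo}

\begin{proof}
For $i\in\Sigma$, the density theorem provides $f$ as in lemma \ref{lem-split}(2). Invert $f$
in the filtration of $\CT_\J(TA)$. As $\CT_\J$ commutes with colimits, the total object
becomes $\CT_\J(T_iA)$. The piece $T^{(a)}\CT_\J(A)$ becomes $T_i\CT_\J(A)$ if $i\in J_a$, and
zero otherwise. This proves the first isomorphism for $\lambda=e_i$, and so for all $\lambda$,
since the $T_i$ are equivalences. The second follows from lemma \ref{lem-stalk}(3).

In (2), part (1) shows that $\CT_\J(A)$ is non-zero on the component of degrees
$(-\lambda_{J_a})$. So $\mathsf p^*A$ is non-zero on the corresponding component of $\Bun_P$.
\end{proof}

\section{Rigidity of sheaves without degenerate constituents}

Our aim is to recover $A|_{U_\mu}$ from
$\Gamma_\mu(A)=\bigoplus_\lambda V_{\mu,(\lambda)}^\vee\otimes h_{-\lambda}(A)$. We first
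compare the functors $h_\lambda$ with one another, and then show that they detect all the
stalks.

\subsection{The Lubin--Tate case}

Let $G=GL_n(K)$ and $b=\OO(1/n)$, so that $G_b=D^\times$. Put $\tau=\JL(\pi)$ and
$S'=i_{b!}\tau$. A proper subbundle of $\OO(1/n)$ has degree at most $0$, so every subsheaf of
colength one is trivial. If $T^\vee$ is the operator adjoint to $T$, we therefore have
$T^\vee S'=i_{1!}R$. By \cite[IX.3]{FS}, the complex $R$ is, up to a Tate twist, the $\tau$-part
of the compactly supported cohomology of the Lubin--Tate tower, shifted by $[n-1]$. We use two
results about it.

\begin{itemize}
\item (Boyer, \cite[Th\'eor\`eme 2.3.5]{Bo1}.) The group $H^j(R)$ vanishes unless
$0\leq j\leq t-1$. In this range it is the tensor product of an irreducible representation of
$G$ and an irreducible $g$-dimensional representation of $W_K$. For $j=0$ the former is $\pi$.
\item (Dat, \cite[Th\'eor\`eme A]{Da}.) Up to twist, the total cohomology of the complex of
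derived $G$-homomorphisms from the cohomology complex of the tower to $\pi$ is
$\tau\otimes\phi$, monodromy included. Being indecomposable, it lies in one degree. So, up to
shift, $\RHom_G(R,\pi)\simeq\RHom_{D^\times}(\tau,\tau)\otimes\phi$.
\end{itemize}

\begin{propo}\label{prop-LT}
Let $(G,\pi)$ be arbitrary. Fix a factor and put $\beta_k=e_k-e_t$.
\begin{enumerate}
\item The sheaf $T_tS$ is supported on the bundle which is $\OO(1/n)$ in this factor and
trivial in the others.
\item We have $T_{-\beta_k}S=i_{1!}R_k$ for a complex $R_k$, and the map
$y^{\beta_k}:R_k\to\pi$ induces an isomorphism on $\RHom_G(-,\pi)$.
\end{enumerate}
\end{propo}

\begin{proof}
By the K\"unneth formula we may assume that there is one factor. Lemma \ref{lem-split} gives
$R=\bigoplus_kR_k^{\oplus g}$, where $T_k^{-1}S'=i_{1!}R_k$. Each $R_k$ is non-zero, and the
cohomology of $R$ has length $tg$. By Boyer's theorem the $R_k$ are therefore irreducible
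representations, placed in the degrees $0,\dots,t-1$ in some order.

Let $R_k\simeq\pi$ be the one in degree $0$. If $k<t$, apply proposition
\ref{prop-commute}(2) to $S'$, $\lambda=-e_k$ and $\J=([1,k],[k+1,t])$. We get a proper
subbundle of $\OO(1/n)$ of degree $1$, which is impossible. So $k=t$ and $S'\simeq T_tS$. This
proves (1), and shows that $T_{-\beta_k}S=i_{1!}R_k$ for all $k$.

By Dat's theorem the complexes $\RHom_G(R_k,\pi)$ are non-zero, and the $y_i$ induce
isomorphisms between them. So the $y_i$ form a chain of non-zero maps between the $R_k$. The
cohomological degree cannot increase along such a map, so the chain ends at $R_t$. This is the
direction announced in \S\ref{s-local-model}, and (2) follows.
\end{proof}

\subsection{Exclusion of the degenerate constituents}

\begin{propo}\label{prop-cone}
Let $\lambda=\sum_ic_i\alpha_i$ and let $\pi'$ be a constituent of $h_\lambda(S)$. The
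orientation of $\pi'$ has the arrow $i\to i+1$ if and only if $c_i\geq0$. In particular
$h_\lambda(S)$ is $\pi$-primary for $\lambda\geq0$.
\end{propo}

\begin{proof}
We cut only the factor containing $i$. Suppose that $i\to i+1$. Then $r_\J(\pi')\neq0$ for
$\J=([1,i],[i+1,t])$. By proposition \ref{prop-commute}(2), the trivial bundle has a subbundle
of degree $-c_i$. So $c_i\geq0$.

Suppose that $i+1\to i$. Then $r_\J(\pi')\neq0$ for $\J=([i+1,t],[1,i])$. Write
$h_\lambda(S)=h_{\lambda-e_t}(T_tS)$. By propositions \ref{prop-commute}(2) and
\ref{prop-LT}(1), the bundle $\OO(1/n)$ has a proper subbundle of degree $c_i+1$. So
$c_i\leq-1$.
\end{proof}

\begin{lemma}\label{lem-key}
Let $A\in\D_\pi$. If $h_\lambda(A)$ and $h_{\lambda+\alpha_i}(A)$ are both $\pi$-primary, then
$y_i:h_\lambda(A)\to h_{\lambda+\alpha_i}(A)$ is an isomorphism.
\end{lemma}

\begin{proof}
Put $H(\kappa)=\RHom_G(\pi,h_\kappa(A))=\RHom(S,T_\kappa A)$. Then
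$H(\kappa+\beta_k)=\RHom_G(R_k,h_\kappa(A))$. By proposition \ref{prop-LT}(2) and d\'evissage,
the map $y^{\beta_k}:H(\kappa)\to H(\kappa+\beta_k)$ is an isomorphism whenever $h_\kappa(A)$
is $\pi$-primary. Since $\beta_i=\alpha_i+\beta_{i+1}$, we can consider
\[ H(\lambda)\xrightarrow{\ y_i\ }H(\lambda+\alpha_i)
\xrightarrow{\ y^{\beta_{i+1}}\ }H(\lambda+\beta_i). \]
The second map and the composite are isomorphisms, hence so is the first. The cone of $y_i$ on
$h_\lambda(A)$ is thus $\pi$-primary and killed by $\RHom_G(\pi,-)$. It is therefore zero.
\end{proof}

\begin{corol}\label{cor-cone}
For $\lambda\geq0$, the map $y^\lambda:\pi\to h_\lambda(S)$ is an isomorphism.
\end{corol}

\subsection{Detection of the strata}

For a cutting $\J$ and a dominant $M_\J$-bundle $c$, let $\lambda(c)\in\Z^\Sigma$ be the
balanced weight for the pair $(M_\J,\pi_\J)$ whose degree is that of $c$.

\begin{defin}
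Let $A\in\D_\pi$. A \emph{cuspidal datum} of $A$ at $b$ is a pair $(\J,c)$, with $c$ dominant
and inducing $b$, such that $i_c^*\CT_\J(A)$ has a supercuspidal constituent.
\end{defin}

If $i_b^*A\neq0$, some Jacquet module of this stalk has a supercuspidal constituent. By lemma
\ref{lem-stalk} and lemma \ref{lem-inner}(1), or rather its proof applied to each block, $A$
then has a cuspidal datum at $b$.

\begin{propo}\label{prop-detect}
\begin{enumerate}
\item For every degree $d$, the sheaf $T_{\lambda(d)}S$ is supported on the basic stratum.
\item If $(\J,c)$ is a cuspidal datum of $A\in\D_\pi$, then
$r_\J(h_{-\lambda(c)}(A))\neq0$.
\end{enumerate}
\end{propo}

\begin{proof}
\textit{First step: statement (1) for $(M_\J,\pi_\J)$ implies (2) for $\J$.} By (1) we have
$T_{\lambda(c)}i_{1!}\pi_\J=i_{c!}V$, with $V\neq0$ of finite length. Put $V'=i_c^*\CT_\J(A)$.
By lemma \ref{lem-inner}(3), all the constituents of $V$ and $V'$ are isomorphic to one
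supercuspidal representation.

The block of this representation is the category of modules over a Laurent polynomial ring. In
it, $V$ and $V'$ are non-zero complexes supported at the same closed point, and $V$ is perfect.
So $V$ generates the complexes supported at that point, cf.\ \cite{Ne}, and
$\RHom(V,V')\neq0$. The stratum $c$ is open in $\Bun_{M_\J}$, so
\[ \RHom(V,V')=\RHom\bigl(\pi_\J,h_{-\lambda(c)}(\CT_\J A)\bigr). \]
We conclude by proposition \ref{prop-commute}(1).

\smallskip
\textit{Second step: proof of (1), by induction on the semisimple rank.} Suppose that
$T_{\lambda(d)}S$ has a non-zero stalk at a non-basic $b$, and take a cuspidal datum $(\J,c)$
there. Then $M_\J\neq G$, so the first step applies. It gives a constituent $\pi'$ of
$h_{\lambda(d)-\lambda(c)}(S)$ with $r_\J(\pi')\neq0$.

Work in a factor where $b$ is not semistable, and let $J=J_1$. This block has the largest
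slope, so the vector $x=\lambda(c)-(d/t,\dots,d/t)$ satisfies $x_J>0$. Write
$\lambda(d)-\lambda(c)=\sum c_i\alpha_i$. Then
\[ x_{[1,i]}=\lfloor id/t\rfloor-id/t-c_i. \]
By proposition \ref{prop-cone}, this number is $\leq0$ if $\pi'$ has the arrow $i\to i+1$, and
it is $>0$ otherwise. As $x_{[1,t]}=0$, summation by parts gives
\[ x_J=\sum_{i\in J,\ i+1\notin J}x_{[1,i]}\ -\sum_{i\notin J,\ i+1\in J}x_{[1,i]}, \]
where $1\leq i<t$. By proposition \ref{prop-zel}, no arrow of $\pi'$ enters $J$. So $i\to i+1$
in the first sum and $i+1\to i$ in the second. This gives $x_J\leq0$, a contradiction.
\end{proof}

\begin{corol}\label{cor-detect}
Let $A\in\D_\pi$.
\begin{enumerate}
\item If $\Gamma_\mu(A)=0$, then $A|_{U_\mu}=0$.
\item If $b$ is basic of degree $d$ and $h_{-\lambda(d)}(A)=0$, then $i_b^*A=0$.
\end{enumerate}
\end{corol}

\begin{proof}
(1) Let $(\J,c)$ be a cuspidal datum at some $b$ in $U_\mu$. By proposition
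\ref{prop-detect}(2), it is enough to show that $\lambda(c)$ is a weight of $\Gm^\Sigma$ on
$V_\mu$.

Work in one factor. Split each coordinate $\lambda(c)_i$ into $g$ integers differing by at most
one, and call the result $z\in\Z^n$. On a block of $c$ of slope $s$ the $\lambda(c)_i$ are
$\lfloor gs\rfloor$ or $\lceil gs\rceil$. So the coordinates of $z$ on this block lie in
$[\lfloor s\rfloor,\lceil s\rceil]$, and their mean is $s$. For every integer $m$, the function
$(\,\cdot-m)_+$ is affine on that interval. Hence
\[ \sum_j(z_j-m)_+=\sum_j(\nu_{b,j}-m)_+\leq\sum_j(\bar\mu_j-m)_+ . \]
Since $z$ and $\bar\mu$ are integral and have the same sum, $z$ is dominated by $\bar\mu$. The
restriction of $V_\mu$ to the diagonal $GL_n$ contains the representation of highest weight
$\bar\mu$, so it has the weight $z$. The restriction of $z$ to $\Gm^t$ is $\lambda(c)$.

(2) For a cuspidal datum at a basic $b$, every $|J_a|d/t$ is an integer. So $id/t$ is an
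integer at the end point $i$ of each interval $J_a$. The definition of balanced weights then
gives $\lambda(c)=\lambda(d)$, and proposition \ref{prop-detect}(2) applies.
\end{proof}

\subsection{The rigidity theorem}

Embed $\Gm^\Sigma$ in the diagonal torus of $\widehat G$, with its blocks in increasing order.
Let $\lambda_\mu$ be the restriction of the highest weight $\mu$.

\begin{thm}\label{thm-local}
Let $A\in\D_\pi$ be such that $\Gamma_\mu(A)$ is $\pi$-primary, and put
$E=h_{-\lambda_\mu}(A)$. Then $h_{-\lambda}(A)\simeq E$ for every weight $\lambda$ of $V_\mu$,
and the adjunction map
\[ \theta:T_{\lambda_\mu}i_{1!}E\longrightarrow A \]
is an isomorphism over $U_\mu$.
\end{thm}

\begin{proof}
Let $\lambda$ be a weight of $\Gm^\Sigma$ on $V_\mu$. The simple roots of $\widehat G$ restrict
to $0$ or to some $\alpha_i$. So $\lambda$ is reached from $\lambda_\mu$ through a chain of
weights of $V_\mu$, subtracting one $\alpha_i$ at each step.

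Every $h_{-\kappa}(A)$ along the chain is a summand of $\Gamma_\mu(A)$, so it is $\pi$-primary.
The same is true for $A'=T_{\lambda_\mu}i_{1!}E$, by proposition \ref{prop-cone} and
d\'evissage in $E$, because $\lambda_\mu-\kappa\geq0$. By lemma \ref{lem-key}, the natural
transformation $y^{\lambda_\mu-\lambda}:h_{-\lambda_\mu}\to h_{-\lambda}$ is an isomorphism on
both $A$ and $A'$.

By construction $h_{-\lambda_\mu}(\theta)$ is an isomorphism. Hence so is every
$h_{-\lambda}(\theta)$, and so is $\Gamma_\mu(\theta)$. Apply corollary \ref{cor-detect}(1) to
the cone of $\theta$.
\end{proof}

\subsection{The eigensheaf and its stalks}

A Hecke eigensheaf with eigenvalue $\phi$ is an object $\G\in\D$ with Weil-equivariant
isomorphisms $T_V\G\simeq\G\otimes(V\circ\phi)$, compatible with composition and fusion. The
excursion operators act on it by scalars, so it lies in $\D_\pi$. The construction below is the
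usual one from the spectral action, cf.\ \cite[Chapter X]{FS} and \cite{AL}. What we need is its
stalk at the trivial bundle and its uniqueness.

\begin{propo}\label{prop-eigen}
There is a Hecke eigensheaf $\F_\phi$ with eigenvalue $\phi$ and $i_1^*\F_\phi\simeq\pi$. Its
underlying sheaf is unique up to isomorphism. For every $\mu$ we have
\[ \F_\phi|_{U_\mu}\simeq(T_{\lambda_\mu}S)|_{U_\mu}. \]
In particular $\F_\phi$ is ULA.
\end{propo}

\begin{proof}
Choose one coordinate $u_v$ among the $u_i$ of each factor. The open substack of $\widehat X$
where all the $y_i$ are invertible is $\Spec\Lambda[[(u_v)_v]]\times\prod_vB\Gm$. If $\iota$ is
the point $\phi$, it follows that
\[ \iota_*\Lambda=\bigoplus_d\LL^{\lambda(d)}[y^{-1}]/(u_v)_v, \]
and the $u_v$ form a regular sequence here.

Let $\tilde\pi$ be the local cohomology complex, at the trivial character, of the universal
unramified twist of $\pi$. By \cite[IX.7.4]{FS} the $u_v$ act on it as local coordinates on the
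torus of unramified characters. So their Koszul complex on $\tilde\pi$ is $\pi$. Put
\[ \F_\phi=\iota_*\Lambda*i_{1!}\tilde\pi=\bigoplus_dT_{\lambda(d)}S[y^{-1}],
\qquad S[y^{-1}]=\varinjlim_{\lambda\geq0}T_\lambda S. \]
It is an eigensheaf by the projection formula, and $i_1^*\F_\phi=\pi$ by corollary
\ref{cor-cone}.

Let $\G$ be any eigensheaf as in the statement, with components $\G^d$. Lemma
\ref{lem-split}(2) gives $T_i\G\simeq\G$, and the $y_i$ are invertible on $\G$ because they are
so for $\phi$. The adjunction map $S\to\G^0$ therefore extends to $S[y^{-1}]\to\G^0$. Its cone
$C$ satisfies $h_0(C)=0$, and $T_\lambda C\simeq C$ for $\lambda$ of degree zero. So all
$h_\lambda(C)$ vanish, and $C=0$ by proposition \ref{prop-detect}(2). As
$\G^d\simeq T_{\lambda(d)}\G^0$, we get $\G\simeq\F_\phi$.

Finally $h_\lambda(\F_\phi)\simeq\pi$ for all $\lambda$, so theorem \ref{thm-local} gives the
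restriction to $U_\mu$.
\end{proof}

\begin{propo}\label{prop-stalks}
Let $P$ be the standard parabolic subgroup given by the Harder--Narasimhan filtration of $b$,
and let $c$ be the graded bundle. If $r_P(\pi)=0$, then $i_b^*\F_\phi=0$. Otherwise there is an
integer $s_b(\pi)$ such that
\[ i_b^*\F_\phi\simeq\JL(r_P\pi)\otimes\eta_c^{-1}\,[s_b(\pi)-\delta_b], \]
and $s_b(\pi^\vee)=-s_b(\pi)$.
\end{propo}

\begin{proof}
Since $h_\lambda(\F_\phi)\simeq\pi$ for all $\lambda$, propositions \ref{prop-detect}(2) and
\ref{prop-zel} show that every cuspidal datum of $\F_\phi$ has an increasing cutting.

Suppose first that $b$ is basic of degree $d$, and write $T_{\lambda(d)}S=i_{b!}V$. By
corollary \ref{cor-detect}(2), applied to the cone of the adjunction map, we have:
\begin{equation}\tag{$*$}
A\in\D_\pi\ \text{ and }\ h_{-\lambda(d)}(A)\simeq\pi\quad\Longrightarrow\quad i_b^*A\simeq V.
\end{equation}
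So $i_b^*\F_\phi\simeq V$, and lemma \ref{lem-inner}(2) shows that all the constituents of $V$
are $\JL(\pi)$. Moreover $\RHom(V,V)=\RHom_G(\pi,\pi)$. If $V$ had cohomology in two degrees,
a map from the top group to the bottom one would give a negative self-extension. If its only
cohomology group were reducible, it would have a non-scalar endomorphism. Hence
$V\simeq\JL(\pi)[s_b(\pi)]$ for some integer $s_b(\pi)$.

The Verdier dual of $\F_\phi$ is an eigensheaf for $\phi^\vee$, cf.\ \cite[IX.2.2]{FS}, and on
basic strata Verdier duality is the smooth dual. Uniqueness gives $s_b(\pi^\vee)=-s_b(\pi)$. It
also shows that $s_b$ is unchanged when $\pi$ is twisted by a character.

Now let $b$ be arbitrary. By lemma \ref{lem-stalk}, the parameter of a constituent of
$i_c^*\CT_P(\F_\phi)$ is given by an ordered partition of $\Sigma$ which is refined by an
increasing cutting. So this partition is the increasing cutting $\J$ with $P_\J=P$. Such a
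cutting exists exactly when $r_P(\pi)\neq0$, which proves the first assertion.

If it exists, then $i_c^*\CT_P(\F_\phi)=i_c^*\CT_\J(\F_\phi)$, and
$h_{-\lambda(c)}(\CT_\J\F_\phi)\simeq\pi_\J$ by proposition \ref{prop-commute}(1). Applying
$(*)$ to $(M_\J,\pi_\J)$ gives the formula, with $s_b(\pi)=s_c(\pi_\J)$. The last assertion
follows because $r_P(\pi^\vee)$ is a twist of $r_P(\pi)^\vee$.
\end{proof}

\section{Shimura varieties and Igusa varieties}\label{s-global}

\subsection{The Igusa sheaf}\label{s-igusa}

Let $F=F^+F_0$ be a CM field, with $F_0$ imaginary quadratic. Let $B$ be a central simple
$F$-algebra of degree $n$ with an involution of the second kind. We suppose that $B$ is either a
matrix algebra, or a division algebra each of whose localizations is split or a division
algebra. Let $\mathbf G/\Q$ be an associated unitary similitude group, of any signature, and
suppose that it is anisotropic modulo its centre.

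Let $p$ be an odd prime which splits as $uu^c$ in $F_0$, and suppose that $B$ splits above $p$.
Then
\[ G=\mathbf G_{\Q_p}=\Gm\times\prod_{v\mid u}\Res_{F_v/\Q_p}GL_n. \]
Fix a neat level $K^p$ and an irreducible algebraic representation $\xi$, with local system
$\W$. Let $\Sh$ be the tower of Shimura varieties of tame level $K^p$, of dimension $\mathsf d$.
Let $\mathsf E$ be the completion of the reflex field at a place above $p$, and $\mathbb T$ the
spherical Hecke algebra away from $p$ and a finite set of bad primes.

\begin{propo}[cf.\ \cite{Zh,DHKZ1,DHKZ2}]\label{prop-igs}
Let $\mu$ be the Hodge cocharacter, with the sign required by our conventions. There is a ULA
sheaf $\I$ on $U_\mu$, with an action of $\mathbb T$, which has the following properties.
\begin{enumerate}
\item Its pullback to the flag variety is $R\pi_{HT,*}\W$.
\item We have $\Gamma_\mu(\I)\simeq R\Gamma(\Sh,\W)\langle\mathsf d\rangle$, equivariantly for
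$\mathbb T$ and $G(\Q_p)\times W_{\mathsf E}$.
\item Its stalk at $b$ is $R\Gamma(\Ig^b,\W)$, where the Igusa variety $\Ig^b$ has dimension
$\delta_b$.
\item If $p$ is unramified in $F$, it is perverse: $i_b^*\I$ lies in degrees $\leq\delta_b$ and
$i_b^!\I$ in degrees $\geq\delta_b$.
\end{enumerate}
\end{propo}

Let $\Pi$ be an automorphic representation contributing to $H^*(\Sh,\W)$, with maximal ideal
$\m\subset\mathbb T$. From now on we suppose that $\pi=\Pi_p$ is essentially square-integrable,
that is, that its parameter $\phi$ is discrete.

Cohomological automorphic representations of $\mathbf G$ have an isobaric base change which is
compatible with the local one at the primes split in $F_0$. See \cite[Theorem A.1]{Sh2} for
matrix algebras, and \cite[VI.2]{HT} and \cite{HLab} for division algebras. By strong
multiplicity one, every such representation with the ideal $\m$ has the component $\pi$ at $p$.
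Matsushima's formula and admissibility then give the following.

\begin{lemma}\label{lem-matsushima}
Each $H^j(\Sh,\W)_\m$ is a finite direct sum of copies of $\pi$.
\end{lemma}

\begin{defin}
We put $\I[\Pi]=R\Gamma_\n(\I_\m)$, and we write $H^j(\Ig^b,\W)[\Pi]$ for the cohomology of its
stalk at $b$.
\end{defin}

ULA sheaves decompose according to their semisimple parameters, cf.\ the appendix of
\cite{HL}. So $\I[\Pi]$ is a direct summand of $\I_\m$.

\subsection{Local-global compatibility}

\begin{thm}\label{thm-global}
There is a non-zero finite-dimensional vector space $\mathsf M(\Pi)$ such that
\[ \I[\Pi]\simeq\mathsf M(\Pi)\otimes\F_\phi|_{U_\mu}. \]
The Hecke operators away from $p$ act through $\mathsf M(\Pi)$.
\end{thm}

\begin{proof}
Let $A\in\D_\pi$ be the extension by zero of $\I[\Pi]$. By proposition \ref{prop-igs}(2) and
lemma \ref{lem-matsushima}, we have $\Gamma_\mu(A)=R\Gamma(\Sh,\W)_\m\langle\mathsf d\rangle$,
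which is non-zero and $\pi$-primary. Theorem \ref{thm-local} gives
$A\simeq T_{\lambda_\mu}i_{1!}E$ over $U_\mu$, and shows that $\Gamma_\mu(A)$ is a sum of
copies of $E$. It remains to prove that $E$ is a semisimple representation placed in degree $0$.

Let $b$ be the basic point of $U_\mu$ and $s=s_b(\pi)$. By propositions \ref{prop-eigen} and
\ref{prop-stalks}, the functor $i_b^*T_{\lambda_\mu}i_{1!}$ sends $\pi$ to $\JL(\pi)[s]$. By
d\'evissage, $H^{j-s}(i_b^*A)$ has the same length as $H^j(E)$. But $i_b^*A$ lies in degree $0$,
since the basic Igusa variety has dimension zero. So $E$ lies in degree $s$, and
$H^*(\Sh,\W)_\m$ lies in degree $\mathsf d+s$.

The hard Lefschetz isomorphism for the canonical bundle is Hecke equivariant, so $s=0$. Then $E$
is a summand of $H^{\mathsf d}(\Sh,\W)_\m$, and $E=\mathsf M(\Pi)\otimes\pi$ by lemma
\ref{lem-matsushima}. We conclude by proposition \ref{prop-eigen}. The last assertion holds
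because the map $\theta$ is functorial in $A$.
\end{proof}

Applying $\Gamma_\mu$ and the eigensheaf property, we obtain the following isomorphism, in which
no semisimplification is taken.

\begin{corol}
As representations of $G(\Q_p)\times W_{\mathsf E}$,
\[ H^{\mathsf d}(\Sh,\W)_\m(\mathsf d/2)\simeq
\mathsf M(\Pi)\otimes\pi\otimes(V_\mu^\vee\circ\phi)|_{W_{\mathsf E}}. \]
In particular the left-hand side is Frobenius semisimple.
\end{corol}

\subsection{Cohomology of Igusa varieties}

We now suppose that $p$ is unramified in $F$. For $b$ in $U_\mu$, let $P$ and $c$ be as in
proposition \ref{prop-stalks}.

\begin{thm}\label{thm-igusa}
We have $H^j(\Ig^b,\W)[\Pi]=0$ for $j\neq\dim\Ig^b$, and
\[ H^{\dim\Ig^b}(\Ig^b,\W)[\Pi]\simeq\mathsf M(\Pi)\otimes\JL(r_P\pi)\otimes\eta_c^{-1}. \]
\end{thm}

\begin{proof}
By theorem \ref{thm-global} and proposition \ref{prop-stalks}, we only have to show that
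$s_b(\pi)=0$ when $r_P(\pi)\neq0$. The stalk of $\I[\Pi]$ is non-zero in degree
$\delta_b-s_b(\pi)$, so perversity gives $s_b(\pi)\geq0$. By Poincar\'e duality, $\Pi^\vee$
contributes to $H^*(\Sh,\W^\vee)$. The same argument gives $-s_b(\pi)=s_b(\pi^\vee)\geq0$.
\end{proof}

Consider finally the simple Shimura varieties of \cite{Sh1}. For these, $B$ is a division
algebra, $p$ is inert in $F^+$, and the signature is arbitrary. Shin extended the second basic
identity of Harris--Taylor \cite[V.5.4]{HT} to them, cf.\ \cite[Theorem 6.7]{Sh1}: in the
Grothendieck group of $\mathbf G(\mathbb A^{\infty,p})\times G_b$, the Euler characteristic
$[H_c^*(\Ig^b,\W)]$ is a constant multiple of $\mathrm{Red}_b[H^*(\Sh,\W)]$. Here
$\mathrm{Red}_b$ is a Jacquet functor to the Levi of $P$, followed by the Jacquet--Langlands map
and a twist by a character.

\begin{thm}\label{thm-simple}
For these varieties $\I_\m=\I[\Pi]$. Hence $\I_\m\simeq\mathsf M(\Pi)\otimes\F_\phi|_{U_\mu}$,
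and theorem \ref{thm-igusa} describes the whole of $H^*(\Ig^b,\W)_\m$.
\end{thm}

\begin{proof}
Apply Shin's identity to $\W^\vee$ and use Poincar\'e duality. By lemma \ref{lem-matsushima},
the class $[i_b^*\I_\m]$ is zero if $r_P(\pi)=0$, and otherwise it is a multiple of a single
irreducible representation.

Write $\I_\m=\I[\Pi]\oplus\G$. The constituents of the stalks of the two summands have different
parameters, so they cannot cancel each other. If $r_P(\pi)\neq0$, then $[i_b^*\I[\Pi]]\neq0$ by
theorem \ref{thm-igusa}. So in both cases $[i_b^*\G]=0$.

If $\G\neq0$, choose $b$ open in its support. Then $i_b^*\G=i_b^!\G$. As $\G$ is perverse, this
stalk is a non-zero admissible representation placed in one degree. Its class is non-zero, which
is a contradiction.
\end{proof}

\rem The same proof applies to any datum of \S\ref{s-igusa}, with $p$ unramified, for which the
second basic identity is known.

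\end{document}
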